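\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{\hspace{\parindent}\bf Theorem}[section]
\newtheorem{Proposition}{\hspace{\parindent}\bf Proposition}[section]
\newtheorem{Corollary}{\hspace{\parindent}\bf Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\qed}{\hfill$\square$\vspace{0.3cm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\textbf{Aronson--B\'enilan estimates and higher regularity for anisotropic nonlocal porous medium equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\LL$ be any nondegenerate symmetric stable operator of order $\sigma$ in $\R^N$. We prove that nonnegative solutions of $\partial_tu+\LL u^m=0$ satisfy the Aronson--B\'enilan estimate $\partial_tu\ge-Cu/t$ if and only if $m>(N-\sigma)_+/N$. In the fast diffusion part of this range solutions are smooth, and each of their derivatives is pointwise dominated by the solution itself, however singular the spectral measure may be. For $m>1$, in contrast, a singular spectral measure can make the generic solution nowhere smooth. The main tool is a comparison of occupation measures, obtained by inserting waiting times into the paths of the stable process.
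\end{abstract}

\noindent{\makebox[1in]\hrulefill}\newline
2020 \textit{Mathematics Subject Classification.} 35R11, 35B45, 35B65, 35K55, 60G52.
\newline\textit{Keywords and phrases.} Nonlocal diffusion, anisotropic stable operators, fast diffusion, Aronson--B\'enilan estimate, Harnack inequality, regularity.

\section{Introduction and main results}

This paper is concerned with pointwise estimates and smoothness for the nonlinear problem
\begin{equation}\label{eq:main}
\left\{
\begin{array}{ll}
\partial_t u+\LL u^m=0\quad&\text{in }Q:=\R^N\times\R_+,\\[2mm]
u(\cdot,0)=u_0\quad&\text{in }\R^N,
\end{array}
\right.
\end{equation}
where $m>0$, $0\le u_0\in L^1(\R^N)\cap L^\infty(\R^N)$, $u_0\not\equiv0$, and $\LL$ is a symmetric stable operator of order $\sigma\in(0,2)$,
\begin{equation}\label{eq:operator}
\LL f(x)=\int_{\mathbb{S}^{N-1}}\int_0^\infty\left(f(x)-\frac{f(x+r\theta)+f(x-r\theta)}2\right)\frac{dr}{r^{1+\sigma}}\,d\mu(\theta).
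\end{equation}
All we ask of the \emph{spectral measure} $\mu\ge0$ is that it be finite and that its support span $\R^N$. The uniform measure gives the fractional Laplacian, and an atomic one gives
\begin{equation}\label{eq:axes}
\LL=\sum_{j=1}^N(-\partial_{x_jx_j})^{\sigma/2}.
\end{equation}
By~\cite{TEJ}, problem~\eqref{eq:main} has a unique distributional solution which is bounded in $L^1\cap L^\infty$ and continuous in time with values in $L^1_{\rm loc}$. The solution map is order preserving and contractive in $L^1$, and it does not increase the $L^1$ and $L^\infty$ norms.

When $\LL=-\Delta$, much of the theory rests on the estimate of Aronson and B\'enilan~\cite{AB},
\begin{equation}\label{eq:AB}
\partial_tu\ge-\frac Ct\,u,
\end{equation}
valid for $m>(N-2)_+/N$. Its proof uses a Bochner type computation, and the corresponding curvature--dimension inequality fails for the fractional Laplacian~\cite{SWZ}. What survives for nonlocal operators is the scaling argument of B\'enilan and Crandall~\cite{BC}. Comparing $u$ with the solution $\lambda u(x,\lambda^{m-1}t)$ one finds
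\begin{equation}\label{eq:BC}
\partial_tu\ge-\frac u{(m-1)t}\quad\text{if }m>1,\qquad \partial_tu\le\frac u{(1-m)t}\quad\text{if }m<1.
\end{equation}
For $m=1$ inequalities of this kind reduce to properties of the heat kernel; see~\cite{WZ}. Neither argument gives~\eqref{eq:AB} for fast diffusion, $m<1$, and we are not aware of any previous proof in that case, even for the fractional Laplacian. Our first result identifies the exact range of validity for every stable operator. We write $m_c=(N-\sigma)_+/N$.

\begin{Theorem}\label{th:AB}
If $m>m_c$, there is a constant $C$, depending only on $\LL$ and $m$, such that every solution of problem~\eqref{eq:main} satisfies~\eqref{eq:AB} in the sense of distributions in $Q$. If $0<m\le m_c$, no solution satisfies~\eqref{eq:AB} in $Q$, whatever the constant.
\end{Theorem}

The substance of this theorem is the range $m_c<m<1$, where we prove much more. To put the result in context, recall that for the fractional Laplacian the basic theory is in~\cite{PQRV}, quantitative positivity estimates in~\cite{BV}, and the existence of classical solutions in~\cite{VPQR}; rough kernels are treated in~\cite{PQR-sing}. The method of~\cite{VPQR} is to view the equation as a linear one with a singular forcing, $\partial_tu+\LL u=\LL f$. De Pablo, Quir\'os and Rodr\'{\i}guez~\cite{PQR} studied this linear equation for anisotropic operators, with the declared purpose of obtaining higher regularity for $\partial_tu+\LL\phi(u)=0$. They also conjectured that the derivatives of a stable heat kernel are always bounded by the kernel. Further linear results for singular kernels can be found in~\cite{DR,FR,FR2,RS}. The next theorem gives higher regularity for the nonlinear problem, in the pointwise form suggested by that conjecture.

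\begin{Theorem}\label{th:main}
Let $m_c<m<1$. Every solution of problem~\eqref{eq:main} is positive and of class $C^\infty$ in $Q$. For all integers $j,l\ge0$,
\begin{equation}\label{eq:derivatives}
|\partial_t^jD_x^lu(x,t)|\le\frac{C}{t^j\,\ell(t)^l}\,u(x,t),\qquad \ell(t)=\big(t\,\|u(\cdot,t)\|_\infty^{m-1}\big)^{1/\sigma},
\end{equation}
where $C$ depends only on $\LL$, $m$, $j$ and $l$.
\end{Theorem}

In particular $|\partial_tu|=|\LL u^m|\le Cu/t$. By integration we get a Harnack inequality which works both forward and backward in time,
$$
u(x,t)\le Cu(x',t')\qquad\text{if }|x-x'|\le\ell(t),\quad t/2\le t'\le2t.
$$
This is a property of global solutions. For the operator~\eqref{eq:axes} the local Harnack inequality can fail even for harmonic functions~\cite{BassChen}.

In the isotropic case the length $\ell(t)$ may be replaced by its pointwise version.

\begin{Corollary}\label{cor:isotropic}
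If $\LL=(-\Delta)^{\sigma/2}$ and $m_c<m<1$, then~\eqref{eq:derivatives} holds with $(t\,u(x,t)^{m-1})^{1/\sigma}$ in place of $\ell(t)$.
\end{Corollary}

We will see that this improvement is false in general. A solution may have ridges much thinner than its local diffusion length, fed by long jumps from distant regions. Theorem~\ref{th:main} says that these ridges nevertheless evolve on the time scale $t$.

The restriction $m<1$ in Theorem~\ref{th:main} is not technical. For the fractional Laplacian, positive solutions are smooth in space also when $m>1$; see for instance~\cite{BFR}. For singular spectral measures this is no longer so.

\begin{Theorem}\label{th:slow}
Let $m>1$, $N>1+\sigma$, and let $\LL$ be given by~\eqref{eq:axes}. There is an integer $n=n(N,\sigma,m)$ with the following property. For all $u_0$ outside a meagre subset of the complete metric space $\{u_0\in L^1(\R^N):0\le u_0\le1\}$, there is no open subset of $Q$ in which the spatial derivatives of $u$ up to order $n$ are bounded.
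\end{Theorem}

Let us describe the proof of Theorem~\ref{th:main}. The function $u^m$ solves a linear equation, associated to the stable process run with the clock $\int b(X_s)\,ds$, where $b$ is a multiple of $u^{1-m}$. The weight $b$ determines a critical radius at each point, like the one used by Shen~\cite{Shen} for Schr\"odinger operators. The obstacle to~\eqref{eq:AB} comes from paths that travel far while the clock hardly advances. We show that such a path can be made to wait at the place where the critical radius is smallest, at a bounded cost and without changing its endpoint. This yields a Harnack inequality, and then H\"older continuity in time relative to the solution. The passage to higher regularity uses the linearization with singular forcing of~\cite{PQR,VPQR}, which we carry out in a space weighted by the solution. The constants are not explicit, and we do not determine the best one in~\eqref{eq:AB}.

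\medskip

\noindent\textsc{Organization of the paper. } Section~\ref{sec:process} contains the estimates for the stable process. Their consequences for linear equations are drawn in Section~\ref{sec:linear}. Theorems~\ref{th:AB} and~\ref{th:main} are proved in Section~\ref{sec:fast}, and Theorem~\ref{th:slow} in Section~\ref{sec:slow}.

\section{Properties of the stable process}\label{sec:process}

Here we prove the waiting estimate on which everything else depends. In this section and the next we fix an exponent $p>\max\{1,N/\sigma\}$. Constants may always depend on $\LL$ and $p$. The mean value of $f$ on a set $B$ is denoted by $\langle f\rangle_B$.

\subsection{Potentials}

We may assume that $\mu$ is even. Let $X$ be the process generated by $-\LL$, and let $d\nu=r^{-1-\sigma}dr\,d\mu(\theta)$ be its L\'evy measure. Its transition density is $P_s(x)=s^{-N/\sigma}\Phi(xs^{-1/\sigma})$, where $\Phi$ is smooth, bounded and positive; see~\cite[Section 2]{PQR}. Thus
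\begin{equation}\label{eq:Pnorm}
\|P_s\|_q=C_q\,s^{-\frac N\sigma(1-\frac1q)},\qquad 1\le q\le\infty .
\end{equation}
Given a bounded Borel function $b\ge0$ we put
$$
A_s=\int_0^sb(X_r)\,dr,\qquad G_bf(x)=\E_x\int_0^\infty e^{-A_s}f(X_s)\,ds .
$$
The Markov property gives
\begin{equation}\label{eq:Hj}
H_jf(x):=(G_b\,b)^jG_bf(x)=\E_x\int_0^\infty e^{-A_s}\frac{A_s^j}{j!}f(X_s)\,ds .
\end{equation}

We use the Feynman--Kac formula in the following form. If $h$ and the distribution $\LL h$ are bounded functions, then $h$ has a continuous version and $h(X_s)+\int_0^s\LL h(X_r)\,dr$ is a martingale. Hence, if $A_\infty=\infty$ almost surely and $h,f,g$ are bounded, with $f,g\ge0$,
\begin{equation}\label{eq:FK}
(\LL+b)h=f-g\quad\Longrightarrow\quad h+G_bg=G_bf .
\end{equation}
Conversely, if $f$ and $G_b|f|$ are bounded, then $(\LL+b)G_bf=f$.

\begin{Proposition}\label{pro:lower}
For every $L\ge1$ there is $K_0\ge L$ such that, if $\|b\|_{L^p(B_{K_0})}\le M$, $x\in B_L$, $1\le s\le2$ and $f\ge0$, then
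$$
\E_x\big[e^{-A_s}f(X_s);\,X_{[0,s]}\subset B_{K_0}\big]\ge c(L,M)\int_{B_L}f .
$$
\end{Proposition}

\noindent{\it Proof. } We may assume that $f$ vanishes outside $B_L$ and $\int f=1$. Then $\E_xf(X_s)\ge c_1(L)>0$. A path from $B_L$ to $B_L$ which leaves $B_{K_0}$ has oscillation at least $K_0-L$ on one half of $[0,s]$. The increment over the other half is independent of this event and has a bounded density. So, for $K_0$ large, these paths contribute at most $c_1/2$ to $\E_xf(X_s)$. Next, bounding the kernel of the longer time interval by a constant and using~\eqref{eq:Pnorm} for the other one,
$$
\begin{aligned}
\E_x\big[A_sf(X_s);\,X_{[0,s]}\subset B_{K_0}\big]&\le\int_0^s\!\int\!\!\int_{B_{K_0}}P_r(y-x)b(y)P_{s-r}(z-y)f(z)\,dy\,dz\,dr\\
&\le CM\int_0^s\min\{r,s-r\}^{-\frac N{\sigma p}}\,dr\le CM .
\end{aligned}
$$
By Chebyshev's inequality, the paths that stay in $B_{K_0}$ and have $A_s\le4CM/c_1$ contribute at least $c_1/4$. \qed

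\subsection{Moving the endpoint of a path}

We next show that the endpoint of a path can be spread over a ball while the whole path moves only a little. That sums of finitely many jumps have a density is a familiar fact, used for instance to couple L\'evy processes~\cite{SW}. We need a version that leaves out no set of paths of positive probability. Let $\mathbb{P}$ be the law of the process on $[0,s]$, started at the origin.

\begin{Proposition}\label{pro:coupling}
There are constants $C,C_1$ such that, if $0<r^\sigma\le s$, there is a finite measure $\Pi$ on pairs of paths $(\omega',\omega)$ with the following properties.

\noindent{\rm(i)} The distribution of $\omega'$ is at least $\mathbb{P}$.

\noindent{\rm(ii)} $\sup_{[0,s]}|\omega'-\omega|\le C_1r$ almost everywhere.

\noindent{\rm(iii)} The distribution of $(\omega,\omega'_s-\omega_s)$ is at most $C\,\mathbb{P}\otimes r^{-N}\one_{B_{C_1r}}(\xi)\,d\xi$.
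\end{Proposition}

\noindent{\it Proof. } By scaling we take $r=1$. Choose $N$ linearly independent points in the support of $\mu$, and caps $S_1,\dots,S_N$ around them so small that $|\det(\theta_1,\dots,\theta_N)|\ge c>0$ whenever $\theta_i\in S_i$. For $j\ge0$ consider the disjoint symmetric sets
$$
D_{j,i}=\{\varrho\theta:\ \theta\in S_i,\ 2^{-j-1}<|\varrho|\le2^{-j}\},\qquad \nu(D_{j,i})\ge c\,2^{j\sigma}.
$$
Integrating first in the radial variables, we see that the image of the measure $\bigotimes_i\nu|_{D_{j,i}}$ under $(y_1,\dots,y_N)\mapsto\sum y_i$ has a density bounded by $C2^{jN(1+\sigma)}\one_{B_N}$.

Let $n_{j,i}$ be the number of jumps in $D_{j,i}$ during $[0,1]$. Almost surely there is a first $j$ for which $n_{j,1},\dots,n_{j,N}$ are all positive. Therefore
\begin{equation}\label{eq:partition}
1\le\prod_in_{0,i}+\sum_{j\ge1}\sum_{l=1}^N\one_{\{n_{j-1,l}=0\}}\prod_in_{j,i}.
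\end{equation}
Fix $j\ge1$ and $l$. Let $Y$ be the process formed by the jumps of $X$ in $D_{j-1,l}$ during $[0,1]$. It is a martingale independent of $X-Y$, and $\E|Y_1|^2\le\int_{|y|\le1}|y|^2d\nu$. By Doob's inequality, $\sup|Y|\le C_0$ with probability at least $1/2$, where $C_0$ is independent of $j$ and $l$.

Write $J=\sum_iy_i\one_{[t_i,\infty)}$, and let $dJ$ stand for $\prod_idt_i\,d\nu(y_i)$ on $\prod_i([0,1]\times D_{j,i})$. For any functional $F\ge0$, the Mecke formula~\cite[Theorem 4.4]{LP} gives
$$
\begin{aligned}
\E\Big[F(X)\one_{\{n_{j-1,l}=0\}}\prod_in_{j,i}\Big]&=\int\E\big[F(X+J)\one_{\{n_{j-1,l}=0\}}\big]\,dJ\\
&=e^{-\nu(D_{j-1,l})}\int\E F(X-Y+J)\,dJ\\
&\le2e^{-\nu(D_{j-1,l})}\int\E\big[F(X-Y+J);\,\sup|Y|\le C_0\big]\,dJ .
\end{aligned}
$$
Let $\Pi_{j,l}$ be the distribution of $(X-Y+J,X)$ under the measure in the last line. The first term in~\eqref{eq:partition} is treated in the same way, with $Y=0$ and no exponential factor. Let $\Pi$ be the sum of all these measures. Then (i) follows from~\eqref{eq:partition}, (ii) holds with $C_1=N+C_0$, and (iii) holds because $\sum_j2^{jN(1+\sigma)}e^{-c2^{j\sigma}}<\infty$. \qed

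\subsection{A waiting estimate}

For a ball $B$ of radius $r$ we write $[b]_B=r^\sigma\langle b^p\rangle_B^{1/p}$. We say that a bounded function $b\ge0$, $b\not\equiv0$, is an \emph{admissible weight}, with constant $c_0$, if
\begin{equation}\label{eq:admissible}
r^\sigma\inf_Bb\ge c_0\min\{1,[b]_B\}\qquad\text{for every open ball }B .
\end{equation}
It is enough to check this with the essential infimum, since we may take the representative $b(x)=\liminf_{r\to0}\langle b\rangle_{B_r(x)}$. If $\lambda\ge1$, then $\lambda b$ is admissible with the same constant.

Since $p>N/\sigma$, the quantity $[b]_{B_r(x)}=Cr^{\sigma-N/p}\|b\|_{L^p(B_r(x))}$ increases with the ball, and goes continuously from $0$ to $\infty$ with $r$. We define the \emph{critical radius} $R(x)$ by $[b]_{B_{R(x)}(x)}=1$. Monotonicity under inclusion shows that $R$ is $1$-Lipschitz, and clearly $R\ge\|b\|_\infty^{-1/\sigma}$. From~\eqref{eq:admissible} we get
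\begin{equation}\label{eq:A1}
\inf_{B_r(x)}b\ge c_0\langle b\rangle_{B_r(x)}\quad\text{if }r\le R(x),\qquad \inf_{B_{R(x)}(x)}b\ge c_0R(x)^{-\sigma}.
\end{equation}
In particular $b\ge c(1+|x|)^{-\sigma}$ for some $c>0$. By scaling and Fatou's lemma, $\liminf_j2^{-j/\sigma}\sup_{s\le2^j}|X_s|<\infty$ almost surely. Hence $A_\infty=\infty$, and~\eqref{eq:FK} is available for $b$ and for any larger bounded weight.

Finally, we say that a bounded function $b_1\ge0$ is \emph{$M$-dominated} by $b$ if $[b_1]_{B_{R(x)/2}(x)}\le M$ for all $x$. It is then $M$-dominated by $\lambda b$ for every $\lambda\ge1$. From now on we fix an integer $k$ with $k(\sigma-N/p)\ge N$.

\begin{Theorem}\label{th:waiting}
Let $b$ be admissible, and let $b_1$ be $M$-dominated by $b$. Put $A^1_s=\int_0^sb_1(X_r)\,dr$. There are $\Lambda\ge1$ and $c>0$, depending on $c_0$, and $C$, depending on $c_0$ and $M$, such that
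$$
\E_x\int_0^\infty e^{-\Lambda A_s}\min\{1,A^1_s\}^kf(X_s)\,ds\le C\,\E_{x'}\int_0^\infty e^{-A_s}\one_{\{A_s\ge c\}}f(X_s)\,ds
$$
for every $f\ge0$, whenever $|x-x'|\le c\inf R$.
\end{Theorem}

\noindent{\it Proof. } Let $L=(k+1)C_1+4$, take $K_0$ from Proposition~\ref{pro:lower}, and put $K=4K_0$. Let $R_s=\inf_{r\le s}R(X_r)$. We claim that, for every $s>0$ and $\rho>|x-x'|$,
\begin{equation}\label{eq:claim}
\begin{aligned}
I&:=\E_x\big[e^{-\Lambda A_s}\min\{1,A^1_s\}^kf(X_s);\ K\rho\le R_s<2K\rho\big]\\
&\le C\,\E_{x'}\big[e^{-A_{s'}}f(X_{s'});\ A_{s'}\ge c,\ K\rho/4\le R_{s'}\le4K\rho\big],
\end{aligned}
\end{equation}
where $s'=s+3\rho^\sigma$. The theorem follows by integrating in $s$ and adding over the dyadic numbers $\rho>\inf R/(2K)$, since the conditions on $R_{s'}$ have bounded overlap. Replacing $b$ by $\rho^\sigma b(\rho\,\cdot)$, and similarly for $b_1$, we may take $\rho=1$.

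\medskip

\noindent(i) \emph{Spreading the endpoint.} Put $\bar b(y)=\langle b\rangle_{B_L(y)}$ and $\bar f(y)=\int_{B_L(y)}f$, and consider the path functionals
$$
F=\one_{\{K\le R_s<2K\}}e^{-\Lambda A_s},\qquad \widetilde F=\one_{\{K/2\le R_s<3K\}}\exp\Big(-c_0\Lambda\int_0^s\bar b(X_r)\,dr\Big).
$$
By~\eqref{eq:A1} and the Lipschitz property of $R$, we have $F(\omega')\le\widetilde F(\omega)$ whenever $\sup|\omega'-\omega|<L$. We prove that
\begin{equation}\label{eq:spread}
I\le C\,\E_x\big[\widetilde F\,\bar f(X_s)\big].
\end{equation}
If $s\ge1$, this is Proposition~\ref{pro:coupling} with $r=1$.

If $s<1$ we use the factor $(A^1_s)^k$. Where $F\ne0$ we may replace $b_1$ by $\tilde b=b_1\one_{\{R\ge K\}}$. A ball of radius $r\le L$ containing a point $y$ with $R(y)\ge K$ lies inside $B_{R(y)/2}(y)$. So H\"older's inequality gives
\begin{equation}\label{eq:morrey}
\langle\tilde b\rangle_B\le CMr^{-N/p}\qquad\text{for every ball }B\text{ of radius }r\le L .
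\end{equation}
We write $(A^1_s)^k$ as $k!$ times an integral over $0=t_0<t_1<\dots<t_k<t_{k+1}=s$. On each interval $[t_{i-1},t_i]$ we apply Proposition~\ref{pro:coupling} to the increments of $X$, with $r_i=(t_i-t_{i-1})^{1/\sigma}$. Concatenating the paths we obtain
$$
I\le C\int\E_x\Big[\widetilde F\int f(X_s+\xi_{k+1})\prod_{i=1}^k\tilde b(X_{t_i}+\xi_i)\prod_{i=1}^{k+1}\frac{\one_{\{|\xi_i-\xi_{i-1}|\le C_1r_i\}}}{r_i^N}\,d\xi\Big]dt ,
$$
where $\xi_0=0$. Let $r_j$ be the largest of the $r_i$. In the last product we may replace the $j$-th factor by $Cs^{-N/\sigma}\one_{B_L}(\xi_{k+1})$. We now integrate in $\xi_{j-1},\dots,\xi_1$, then in $\xi_j,\dots,\xi_k$, using~\eqref{eq:morrey} each time, and finally in $\xi_{k+1}$. The inner integral is thus at most
$$
Cs^{-N/\sigma}\bar f(X_s)\prod_{i\ne j}r_i^{-N/p}.
$$
The integral of this product over $t_1,\dots,t_k$ is at most $Cs^{k(1-N/(\sigma p))}\le Cs^{N/\sigma}$, by the choice of $k$. This proves~\eqref{eq:spread}.

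\medskip

\noindent(ii) \emph{Inserting the waiting times.} Let $X$ start at $x$, and consider the stopping time $T=\min\{s,\inf\{r:R(X_r)<3K\}\}$. Let $Y^1,Y^2,Y^3$ be copies of the process on $[0,1]$, started at the origin, independent of each other and of $X$. We build a path $X'$ which starts at $x'$ and follows successively the increments of
$$
Y^1,\qquad X|_{[0,T]},\qquad Y^2,\qquad X|_{[T,s]},\qquad Y^3 .
$$
By the strong Markov property, $X'$ is a copy of the stable process on $[0,s+3]$. Let $A'$ be its clock.

We fix a path $X$ with $\widetilde F\ne0$. Then $R\ge K/2$ along it, and $R(X_T)\le3K$. Let $\mathcal E$ be the event $\{\sup|Y^1|<1,\ \sup|Y^2|<1\}$, which has positive probability. On $\mathcal E$, the part of $X'$ that comes from $Y^2$ stays in $B_3(X_T)$. By~\eqref{eq:A1} this gives
$$
A'_{s+3}\ge c_0(3K)^{-\sigma}.
$$

We next bound $A'_{s+2}$ from above. On $\mathcal E$, each of the two parts of $X$ appears in $X'$ translated by a random vector of $B_3$, whose conditional density is bounded. Their expected contribution to the clock is therefore at most $C_2\int_0^s\bar b(X_r)\,dr$, where $C_2$ depends only on $\LL$ and $p$. The expected contribution of $Y^1$ and $Y^2$ is at most $C\int_0^1\|P_r\|_{p'}\,dr\le C$, because the $L^p$ norms of $b$ on $B_3(x)$ and $B_3(X_T)$ are bounded. By Jensen's inequality,
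$$
\E\big[e^{-A'_{s+2}};\,\mathcal E\,\big|\,X\big]\ge c\exp\Big(-C_2\int_0^s\bar b(X_r)\,dr\Big)\ge c\,\widetilde F,
$$
provided we choose $\Lambda\ge C_2/c_0$.

Finally, on $\mathcal E$ we have $X'_{s+2}\in B_L(X_s)$, and $K_0\le R(X_s)$. Proposition~\ref{pro:lower}, applied to the last part of $X'$ in the ball $B_{K_0}(X_s)$, produces a further factor $c\bar f(X_s)$. On all the paths we have used, the infimum of $R$ lies between $K/2-K_0=K/4$ and $4K$. So the expectation on the right of~\eqref{eq:claim} is at least $c\,\E_x[\widetilde F\bar f(X_s)]$, and we conclude by~\eqref{eq:spread}. \qed

\begin{Corollary}\label{cor:LY}
If $b$ is admissible, then $H_kf\le C(c_0)H_{k+1}f$ for every $f\ge0$.
\end{Corollary}

\noindent{\it Proof. } In~\eqref{eq:Hj} only the part where $A_s\le1$ needs attention. It is covered by Theorem~\ref{th:waiting}, with $b_1=b$ and $x'=x$. \qed

\section{The linear problem}\label{sec:linear}

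We derive two consequences for linear equations with an admissible weight. The first one allows coefficients which are merely measurable in time.

\subsection{A Harnack inequality}

\begin{Theorem}\label{th:harnack}
Let $b$ be admissible, let $b_1$ be $M$-dominated by $b$, with $M\ge1$, and let $0\le a\le M$. Let $y,z\ge0$ be bounded functions on $\R^N\times[0,\infty)$, with $y$ continuous in time with values in $L^1_{\rm loc}$. Assume that
$$
\partial_\tau y+ay+\LL z=0,\qquad bz\le y\le b_1z\ \text{ for }\tau\le3,\qquad y\le Mbz\ \text{ for }\tau\ge3 .
$$
Then there are $c,C>0$, depending on $c_0$ and $M$, such that, for every $\xi$ with $|\xi|\le c\|b\|_\infty^{-1/\sigma}$ and almost every $x$,
$$
\int_1^2z(x,\tau)\,d\tau\le C\int_3^\infty e^{-\tau}z(x+\xi,\tau)\,d\tau .
$$
\end{Theorem}

\noindent{\it Proof. } Let $\beta=2M(1+M)b$. In this proof $A_s$ and $H_j$ refer to the admissible weight $\beta$, and $H=H_{k+1}$. Put $Y=\int_0^3y\,d\tau$.

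\medskip

\noindent(i) \emph{An upper bound.} Choose $\vartheta_0,\dots,\vartheta_{k+1}\in C_0^\infty(0,3)$ with values in $[0,1]$, such that $\vartheta_0=1$ on $[1,2]$ and $\vartheta_{j+1}=1$ on the support of $\vartheta_j$. The functions $Z_j=\int\vartheta_jz\,d\tau$ satisfy
$$
\LL Z_j=\int(\vartheta_j'-a\vartheta_j)\,y\,d\tau\le C\int\vartheta_{j+1}\,y\,d\tau .
$$
The weight $\beta_1=b_1+2\Lambda\beta$ is $(M+2\Lambda)$-dominated by $\beta$, and we have
$$
(\LL+\beta_1)Z_j\le C\beta_1Z_{j+1}\quad\text{for }j<k,\qquad(\LL+\Lambda\beta)Z_k\le CY .
$$
By~\eqref{eq:FK}, $Z_0\le C(G_{\beta_1}\beta_1)^kG_{\Lambda\beta}Y$. If $A^1$ is the clock of $\beta_1$, this reads
$$
Z_0(x)\le C\,\E_x\int_0^\infty e^{-\Lambda A_s}Y(X_s)\int_0^se^{\Lambda A_r-A^1_r}(A^1_r)^{k-1}\,dA^1_r\,ds .
$$
As $\Lambda A_r\le A^1_r/2$, the inner integral is at most $C\min\{1,A^1_s\}^k$. Theorem~\ref{th:waiting} then gives $Z_0(x)\le C\,HY(x+\xi)$.

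\medskip

\noindent(ii) \emph{Moving forward in time.} For $0\le\tau\le3$ let $V=\int_\tau^3e^{a\tau'}z(\tau')\,d\tau'$, so that $\LL V=e^{a\tau}y(\tau)-e^{3a}y(3)$. By~\eqref{eq:FK},
$$
G_\beta y(\tau)\le V+CG_\beta y(3).
$$
The right-hand side is bounded, since $y(3)/\beta$ is bounded and $G_\beta\beta$ is a contraction in $L^\infty$. We apply $(G_\beta\beta)^{k+1}$ and use Corollary~\ref{cor:LY}:
$$
Hy(\tau)\le H_k(\beta V)+CHy(3)\le C\int_\tau^3Hy(\tau')\,d\tau'+CHy(3).
$$
Gronwall's lemma yields $HY\le CHy(3)$.

\medskip

\noindent(iii) \emph{A lower bound.} The function $W=\int_3^\infty e^{3-\tau}z\,d\tau$ satisfies
$$
\LL W=y(3)-(1+a)\int_3^\infty e^{3-\tau}y\,d\tau\ge y(3)-\tfrac12\beta W .
$$
By~\eqref{eq:FK}, $G_\beta y(3)\le W$ and $G_\beta(\beta W)\le2W$. Hence $Hy(3)\le2^{k+1}W$. Putting the three steps together, $Z_0(x)\le CW(x+\xi)$. \qed

\subsection{A resolvent estimate}

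Let $b$ be admissible, and let $h$ be a positive, bounded and continuous function such that
\begin{equation}\label{eq:h}
|\LL h|\le Mbh .
\end{equation}
Let $\mathcal X$ be the Banach space of complex measurable functions with finite norm $\|f\|=\|f/h\|_\infty$. We consider in it the closed operator $\mathcal A=b^{-1}\LL$, with its maximal domain.

\begin{Theorem}\label{th:resolvent}
There are constants $\zeta_0$ and $C$, depending on $c_0$ and $M$, such that $a+i\zeta+\mathcal A$ is invertible whenever $0\le a\le M+1$ and $|\zeta|\ge\zeta_0$, with
$$
\|(a+i\zeta+\mathcal A)^{-1}\|\le C/|\zeta| .
$$
\end{Theorem}

\noindent{\it Proof. } Let $Z_t$ be the position of $X$ when the clock $A$ reaches the value $t$. By optional stopping, for $f$ in the domain of $\mathcal A$,
\begin{equation}\label{eq:dynkin}
\E_xf(Z_t)=f(x)-\int_0^t\E_x\mathcal Af(Z_r)\,dr .
\end{equation}
In particular $\E_xh(Z_t)\le e^{Mt}h(x)$. So, for real $\lambda>M$, the operator $g\mapsto G_{\lambda b}(bg)=\int_0^\infty e^{-\lambda t}\,\E g(Z_t)\,dt$ inverts $\lambda+\mathcal A$ and has norm at most $1/(\lambda-M)$. By the Neumann series, $\lambda+\mathcal A$ is invertible for $\operatorname{Re}\lambda>M$. Using the method of continuity in $a$, and complex conjugation, it is then enough to prove that
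\begin{equation}\label{eq:apriori}
\zeta\|f\|\le C\|(i\zeta+\mathcal A)f\|\qquad\text{for all large }\zeta>0 .
\end{equation}

Suppose that this fails. Then there is a sequence of data $b,h,f,\zeta,x$, with the same $c_0$ and $M$, such that
$$
\zeta\to\infty,\qquad\|f\|=1,\qquad f(x)/h(x)\to1,\qquad\|(i\zeta+\mathcal A)f\|=o(\zeta).
$$
Fix an integer $n\ge1$ and let $\lambda=n\zeta$. By~\eqref{eq:dynkin}, for each $t>0$,
$$
\frac{\E_xf(Z_{t/\lambda})}{h(x)}\to e^{it/n},\qquad\frac{\E_xh(Z_{t/\lambda})}{h(x)}\le e^{Mt/\lambda}\to1 .
$$
Since $|f/h|\le1$, the distribution of $(f/h)(Z_{t/\lambda})$ under the measure with density $h(Z_{t/\lambda})/h(x)$ converges to the Dirac mass at $e^{it/n}$.

Let $\Gamma\ge0$ be continuous on the closed unit disc. We apply Corollary~\ref{cor:LY} to the weight $\lambda b$ and the function $\lambda b\,g$, where $g=h\,\Gamma(f/h)$. It gives
$$
\int_0^\infty e^{-t}t^k\,\E_xg(Z_{t/\lambda})\,dt\le C\int_0^\infty e^{-t}t^{k+1}\,\E_xg(Z_{t/\lambda})\,dt .
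$$
We divide by $h(x)$ and pass to the limit, obtaining
$$
\int_0^\infty e^{-t}t^k\,\Gamma(e^{it/n})\,dt\le C\int_0^\infty e^{-t}t^{k+1}\,\Gamma(e^{it/n})\,dt ,
$$
where $C$ is independent of $n$ and $\Gamma$. Given $0\le\gamma\in C_0^\infty(0,1)$, we choose $\Gamma$ with $\Gamma(e^{it/n})=\gamma(t)$ for $0\le t\le2\pi n$, and let $n\to\infty$. It follows that $t^k\le Ct^{k+1}$ for all $t\in(0,1)$, which is false. This proves~\eqref{eq:apriori}. \qed

\section{The fast diffusion problem}\label{sec:fast}

Until the last subsection we assume that $m_c<m<1$, and we take
$$
p=\frac1{1-m}.
$$
The condition $m>m_c$ says exactly that $p>\max\{1,N/\sigma\}$. It also says that $1/m<N/(N-\sigma)_+$. We use the variables
$$
v(x,\tau)=e^{-p\tau}u(x,e^\tau),\qquad w=v^m,\qquad\tau\in\R,
$$
in which the equation is autonomous,
\begin{equation}\label{eq:v}
\partial_\tau v+pv+\LL w=0 .
\end{equation}
By~\eqref{eq:BC}, $v$ is nonincreasing in $\tau$. Hence, for every $\tau$,
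\begin{equation}\label{eq:super}
\LL w(\tau)+p\,w(\tau)^{1/m}\ge0\qquad\text{in }\mathcal D'(\R^N).
\end{equation}
These properties are invariant under translations and under the scaling $v\mapsto\lambda^{\sigma p}v(\lambda x,\tau)$. From now on constants do not depend on the solution.

\subsection{Admissibility of the weight}

\begin{Proposition}\label{pro:weight}
For every $\tau$ the weight $v(\tau)^{1-m}$ is admissible, and it is $M$-dominated by $v(\tau+3)^{1-m}$. The constants $c_0$ and $M$ depend only on $\LL$ and $m$.
\end{Proposition}

\noindent{\it Proof. } (i) \emph{Domination.} We use a mass estimate in the style of Herrero and Pierre~\cite{HP}. Let $\eta$ be a standard cut-off function supported in $B_r(x)$ and equal to one on $B_{r/2}(x)$, and let $n\ge p$ be an integer. By convexity, $\LL\eta^n\le n\eta^{n-1}\LL\eta\le Cr^{-\sigma}\eta^{nm}$. By H\"older's inequality, $I(\tau)=\int v(\tau)\eta^n$ satisfies $I'\ge-pI-Cr^{N/p-\sigma}I^m$. Integrating the resulting linear inequality for $I^{1-m}$ we get
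$$
[v(\tau)^{1-m}]_{B_{r/2}(x)}\le C\big(1+[v(\tau+3)^{1-m}]_{B_r(x)}\big).
$$
Letting $r\to\infty$, we see that $v(\tau+3)\equiv0$ would imply $v(\tau)\equiv0$. As $u_0\not\equiv0$, it follows that $v(\tau)\not\equiv0$ for all $\tau$. Taking for $r$ the critical radius of $v(\tau+3)^{1-m}$ we obtain the domination.

\medskip

\noindent(ii) \emph{Admissibility.} Write $w=w(\tau)$. By scaling, \eqref{eq:admissible} reduces to
\begin{equation}\label{eq:weakharnack}
\operatorname*{ess\,inf}_{B_1}w\ge c\min\{1,\|w\|_{L^{1/m}(B_1)}\}.
\end{equation}
Fix $q$ with $1/m<q<N/(N-\sigma)_+$. By~\eqref{eq:Pnorm}, the kernel $\int_0^\infty e^{-s}P_s\,ds$ of $G_1$ belongs to $L^1\cap L^q$. Take $\lambda>0$ such that $S=\{w>\lambda\}\cap B_1$ has positive measure, and put
$$
z_0=\kappa\,G_1\one_S,\qquad\text{where}\quad\kappa|S|=\min\{1,c\lambda|S|^{1/q}\}.
$$
If $c$ is small, then $z_0\le C\kappa|S|^{1-1/q}\le\lambda/2$. Moreover $\|z_0\|_{1/m}\le C$, so $\|z_0^{(1-m)/m}\|_p\le C$. Let $\beta=1+pz_0^{(1-m)/m}$ and $z=\kappa\,G_\beta\one_S$. Proposition~\ref{pro:lower} gives $z\ge c\kappa|S|$ in $B_1$. Since $z\le z_0$, we also have
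$$
\LL z+z+pz^{1/m}\le\kappa\one_S .
$$

We claim that $z\le w$. By~\eqref{eq:super}, the difference $d=z-w$ satisfies
$$
\LL d\le\kappa\one_S-z+p(w^{1/m}-z^{1/m}).
$$
Note that $d\le-\lambda/2$ on $S$. So the right-hand side is at most $-d$ where $d>0$, and at most $\Theta|d|$ where $d\le0$, for some large number $\Theta$. Thus $(\LL+\Theta)d\le(\Theta-1)d_+$. The maximum principle, applied after mollification, gives $d\le(1-1/\Theta)\|d_+\|_\infty$, and the claim follows.

We have proved that $w\ge c\min\{1,\lambda|S|^{1/q}\}$ in $B_1$. The supremum of $\lambda|S|^{1/q}$ over $\lambda$ is the weak $L^q$ norm of $w$ in $B_1$, which controls the $L^{1/m}$ norm. This gives~\eqref{eq:weakharnack}. \qed

\subsection{Harnack inequality and H\"older continuity in time}

\begin{Proposition}\label{pro:holder}
There are positive constants $c$, $C$ and $\alpha$ such that, for every $\tau$ and almost every $x$,
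\begin{align}
\label{eq:doubling}
w(x,\tau)&\le Cw(x+\xi,\tau+1)&&\text{if }|\xi|\le c\|v(\tau+1)\|_\infty^{(m-1)/\sigma},\\
\label{eq:holder}
0\le w(x,\tau)&-w(x,\tau+\delta)\le\delta^\alpha w(x,\tau)&&\text{if }\delta>0 .
\end{align}
\end{Proposition}

\noindent{\it Proof. } We apply Theorem~\ref{th:harnack} with $y=v$, $z=w$, $a=p$, $b=v(3)^{1-m}$ and $b_1=v(0)^{1-m}$. Its hypotheses follow from Proposition~\ref{pro:weight} and the monotonicity of $v$. Using monotonicity again we obtain~\eqref{eq:doubling} for $\tau=2$, and by translation for every $\tau$. In particular, the values of $v$ at one point and at times a bounded distance apart are comparable.

It is enough to prove~\eqref{eq:holder} for $\tau=0$. Put $F(\delta)=w(0)-w(\delta)$. For $0<\delta\le1$ we consider
$$
z(\tau)=w(\delta(\tau-2))-w(\delta\tau),\qquad y(\tau)=\frac{v(\delta(\tau-2))-v(\delta\tau)}\delta .
$$
These functions are nonnegative and solve $\partial_\tau y+p\delta y+\LL z=0$. The weight $b=v(3)^{1-m}/\delta$ is admissible, with a constant independent of $\delta$. By the Mean Value Theorem and~\eqref{eq:doubling},
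$$
y\ge bz\quad\text{for }\tau\le3,\qquad y\le\frac{v(-2)^{1-m}}{m\delta}\,z\le Mbz\quad\text{for }\tau\ge0 .
$$
So Theorem~\ref{th:harnack} applies with $b_1=Mb$. Now $z\ge F(\delta)$ for $1\le\tau\le2$, while $z\le F(\delta\tau)-F(\delta)$ for $\tau\ge3$. Hence
$$
F(\delta)\le C\int_3^\infty e^{3-\tau}\big(F(\delta\tau)-F(\delta)\big)\,d\tau ,
$$
that is, $F(\delta)\le\theta\int_3^\infty e^{3-\tau}F(\delta\tau)\,d\tau$ with $\theta=C/(1+C)<1$. Choose $\alpha\in(0,1)$ such that $\theta\int_3^\infty e^{3-\tau}\tau^\alpha d\tau\le1$. The inequality $F(\delta)\le\delta^\alpha w(0)$ is obvious for $\delta\ge1$, and it follows for $\delta\ge3^{-n}$ by induction on $n$. \qed

\subsection{Higher regularity}

\noindent{\it Proof of Theorem~\ref{th:main}. } By translation and scaling, it is enough to assume that $\|v(0)\|_\infty=1$ and to prove that
\begin{equation}\label{eq:goal}
|\partial_\tau^jD_x^lw(x,0)|\le C_{j,l}\,w(x,0).
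\end{equation}
Indeed, $w$ is locally bounded away from zero by Proposition~\ref{pro:weight}. So the bounds~\eqref{eq:goal} at all times imply smoothness, and the chain rule gives~\eqref{eq:derivatives}.

\medskip

\noindent(i) \emph{Time derivatives.} Let $h=\int_0^1w\,d\tau$. By~\eqref{eq:doubling}, $h$ is comparable to $w(\tau)$ for $|\tau|\le3$, and by~\eqref{eq:v} we have $|\LL h|\le Cv(0)$. We regard $\tau\mapsto w(\tau)$ as a curve in the corresponding space $\mathcal X$. By~\eqref{eq:holder} it is bounded in $C^\alpha([-3,3];\mathcal X)$, and we may take $\alpha$ irrational. We show that such a bound, for any irrational $\alpha>0$, implies a bound in $C^{\alpha'}([-1,1];\mathcal X)$, where
$$
\alpha'=\alpha+\min\{\alpha,1\}.
$$
Since the estimates are invariant under time translations, this step can be iterated, and gives~\eqref{eq:goal} for $l=0$.

Fix $|\tau_0|\le1$. Let $w_0=w(\tau_0)$, $b=v(\tau_0)^{1-m}/m$ and $\mathcal A=b^{-1}\LL$. The weight $b$ is admissible, and~\eqref{eq:h} holds with a constant $M\ge p$. Equation~\eqref{eq:v} becomes a linear equation with a singular forcing,
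\begin{equation}\label{eq:forcing}
(\partial_\tau+p+\mathcal A)w=(\partial_\tau+p)f,\qquad f=w-\frac vb=w_0\,\Psi\Big(\frac w{w_0}\Big),
\end{equation}
where $\Psi(r)=r-mr^{1/m}$. The point is that $\Psi'(1)=0$. If $\pi$ is the Taylor polynomial of $w$ at $\tau_0$ of degree $\lfloor\alpha\rfloor$, then near $\tau_0$ we have $\|f-w_0\Psi(\pi/w_0)\|\le C|\tau-\tau_0|^{\alpha'}$. Expanding the smooth curve $w_0\Psi(\pi/w_0)$, we find a polynomial $\tilde\pi$ with coefficients in $\mathcal X$ such that
\begin{equation}\label{eq:taylor}
\|\chi(\tau)f(\tau)-\tilde\pi(\tau)\|\le C|\tau-\tau_0|^{\alpha'}\qquad\text{for all }\tau\in\R .
\end{equation}
Here $\chi\in C_0^\infty(-3,3)$ is a fixed function equal to one on $[-2,2]$.

We multiply~\eqref{eq:forcing} by $\chi$ and take the Fourier transform in $\tau$. With $g=\chi'(w-f)$ and $S(\zeta)=(p+i\zeta+\mathcal A)^{-1}$, we get
$$
\widehat{\chi w}(\zeta)=(p+i\zeta)S(\zeta)\,\widehat{\chi f}(\zeta)+S(\zeta)\,\widehat g(\zeta),\qquad|\zeta|\ge\zeta_0 .
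$$
By Theorem~\ref{th:resolvent}, $\|S^{(n)}(\zeta)\|\le C_n|\zeta|^{-n-1}$. Let $\widehat\psi$ be smooth and supported in $\{1/2\le|\zeta|\le2\}$, and let $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$ with $\delta\le1/(2\zeta_0)$. Then
$$
\psi_\delta*(\chi w)=\mathcal K_1*(\chi f)+\mathcal K_2*g .
$$
The operator valued kernels $\mathcal K_i$ have all their moments equal to zero, and satisfy $\|\mathcal K_i(\tau)\|\le C_n\delta^{-1}(1+|\tau|/\delta)^{-n}$ for every $n$. Using~\eqref{eq:taylor}, and the fact that $g$ is bounded and vanishes for $|\tau-\tau_0|\le1$, we obtain
$$
\|\psi_\delta*(\chi w)(\tau_0)\|\le C_\psi\,\delta^{\alpha'},\qquad|\tau_0|\le1 .
$$
The same holds for the derivatives of $\psi$. Summing the Littlewood--Paley decomposition of $\chi w$ on $[-1,1]$ we get the $C^{\alpha'}$ bound.

\medskip

\noindent(ii) \emph{Space derivatives.} By~\eqref{eq:doubling} and monotonicity, the values of $w(\cdot,0)$ at points a bounded distance apart are comparable. Let now $h$ be the convolution of $w(\cdot,0)$ with a fixed mollifier. Then $h$ is comparable to $w(\cdot,0)$, and $|D^2h|\le Ch$. Moreover, \eqref{eq:super} and $w(\cdot,0)\le1$ give $\LL h\ge-ph$. Splitting $\LL h$ into short and long jumps we deduce
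\begin{equation}\label{eq:tail}
\int_{|y|>1}h(x+y)\,d\nu(y)\le Ch(x).
\end{equation}
Put $\|f\|_{(\alpha)}=\sup_x\|f\|_{C^\alpha(B_1(x))}/h(x)$, with $L^\infty$ in place of $C^0$, and fix an irrational $\gamma\in(0,\min\{\sigma,1\})$. By~\cite[Theorem 1.1]{RS},
$$
\|g\|_{C^\gamma(B_{1/2})}\le C\big(\|g\|_{L^\infty(\R^N)}+\|\LL g\|_{L^\infty(B_1)}\big).
$$
We apply this around each point $x$ to the product of $f$ and a cut-off function equal to one on $B_2(x)$. The error is controlled by~\eqref{eq:tail}, so $\|f\|_{(\gamma)}\le C(\|f\|_{(0)}+\|\LL f\|_{(0)})$. Applying this to derivatives and incremental quotients, as in~\cite[Section 5.3]{CC}, we get
\begin{equation}\label{eq:schauder}
\|f\|_{((n+1)\gamma)}\le C_n\big(\|f\|_{(n\gamma)}+\|\LL f\|_{(n\gamma)}\big),\qquad n=0,1,\dots
\end{equation}

Let $w_j=\partial_\tau^jw(\cdot,0)$. By step (i), $\|w_j\|_{(0)}\le C_j$. Differentiating~\eqref{eq:v} in time, we see that $\LL w_j$ equals $w_0^{1/m}$ times a polynomial in $w_1/w_0,\dots,w_{j+1}/w_0$. On $B_1(x)$ the function $w_0$ is comparable to the constant $h(x)\le1$. Hence bounds on $\|w_j\|_{(n\gamma)}$ for all $j$ imply bounds on $\|\LL w_j\|_{(n\gamma)}$ for all $j$. Now~\eqref{eq:schauder} and induction on $n$ give~\eqref{eq:goal}. \qed

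\noindent\emph{Remark. } The Harnack inequality yields $\|u(\cdot,t)\|_\infty\ell(t)^N\le C\|u_0\|_1$, which bounds $u(\cdot,t)$ in terms of the mass. By monotone approximation, Theorem~\ref{th:main} therefore extends to all nonnegative nontrivial data in $L^1(\R^N)$.

\medskip

\noindent{\it Proof of Corollary~\ref{cor:isotropic}. } We work at $x=0$, $\tau=0$, and scale so that the critical radius of $b=v(0)^{1-m}$ at the origin is one. Then $w\ge c$ in $B_1$ and $\|b\|_{L^p(B_1)}+\|w\|_{L^{1/m}(B_1)}\le C$. Testing~\eqref{eq:super} with a nonnegative bump supported in $B_{1/2}$, we get
\begin{equation}\label{eq:isotail}
\int w(x,0)(1+|x|)^{-N-\sigma}dx\le C .
\end{equation}
By Theorem~\ref{th:main}, $|\LL w|\le Cbw$. Thus a local bound for $w$ in $L^q$, $q\ge1/m$, gives a local bound for $\LL w$ in the Lebesgue space with reciprocal exponent $1/q+1/p\le1$. Interior estimates for the fractional Laplacian then reduce $1/q$ by any amount smaller than $\min\{1,\sigma/N\}-1/p$. After finitely many steps we have $w\le C$ in $B_{1/2}$. We can now repeat the induction in step (ii) on shrinking balls. By~\eqref{eq:isotail} and $|w_j|\le C_jw$, the contribution of the exterior is bounded together with all its derivatives. This gives~\eqref{eq:goal} at the origin, where $v$ is comparable to one, and we scale back. \qed

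\noindent\emph{Remark. } The conclusion of the corollary fails for the operator~\eqref{eq:axes} if $(N-1)(1+\sigma)(1-m)\ge\sigma^2$. This condition holds when $N>1+\sigma$ and $m$ is close to $m_c$. Indeed, suppose the conclusion true, and let $t=1$. Then $r=u^{(m-1)/\sigma}$ is Lipschitz, and $u$ is comparable to $u(x)$ in $B_{cr(x)}(x)$, for $c$ small. From $|\LL u^m|\le Cu$ and the bounds on the derivatives we deduce $\int_{|y|>cr(x)}u^m(x+y)\,d\nu(y)\le Cu(x)$. Hence $u(se_1)\ge cs^{-1-\sigma}$ for large $s$. As $r$ is Lipschitz, this lower bound persists up to a distance $cs^{(1+\sigma)(1-m)/\sigma}$ from the axis. The mass would then be infinite.

\subsection{The Aronson--B\'enilan estimate}

\noindent{\it Proof of Theorem~\ref{th:AB}. } The case $m_c<m<1$ is contained in Theorem~\ref{th:main}, and the case $m>1$ is~\eqref{eq:BC}.

For $m=1$ we recall a classical argument. A one-dimensional symmetric stable law is a mixture of centered Gaussians. The same is then true of $\Phi$ when $\mu$ is a finite sum of atoms, so $x\cdot\nabla\Phi\le0$. By weak approximation this holds for every $\mu$. Hence $t\partial_tP_t\ge-(N/\sigma)P_t$, and we convolve with $u_0$.

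Finally, let $0<m\le m_c$, so that $N>\sigma$, and suppose that a solution satisfies~\eqref{eq:AB}. Then $t^Cu$ is nondecreasing, so $u(\cdot,t)\not\equiv0$ for every $t$. Moreover $\LL u^m\le Cu/t$. Since $P_s*u^m\to0$ as $s\to\infty$, this gives $u^m\le(C/t)\,\mathcal G*u$, where $\mathcal G=\int_0^\infty P_s\,ds$. Splitting this integral and using~\eqref{eq:Pnorm} with $q=1$ and $q=\infty$, we see that $\mathcal G$ belongs to weak $L^{N/(N-\sigma)}$. For a finite $q>1/m$, the weak Young inequality and H\"older's inequality give
$$
\|u^m(\cdot,t)\|_q\le\frac Ct\,\|u^{1-m}(\cdot,t)\|_{N/\sigma}\,\|u^m(\cdot,t)\|_q .
$$
The middle factor is bounded in time, because $(1-m)N/\sigma\ge1$. So $u(\cdot,t)\equiv0$ for large $t$, a contradiction. \qed

\section{The slow diffusion problem}\label{sec:slow}

When $m>1$, a thin structure of small amplitude survives for a long time. A singular kernel transmits it over long distances without smoothing it. We use this to rule out local estimates of high order.

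\medskip

\noindent{\it Proof of Theorem~\ref{th:slow}. } Given a ball $B$, a compact interval $I\subset\R_+$ and $M>0$, let $\mathcal F$ be the set of data for which $\|u(\cdot,t)\|_{W^{n,\infty}(B)}\le M$ for all $t\in I$. It is closed, by $L^1$ contraction. Countably many choices of $B$, $I$ and $M$ suffice, so we only need to show that $\mathcal F$ has empty interior for some $n=n(N,\sigma,m)$.

If not, the interior contains a compactly supported $u_0$ which is not almost everywhere zero in $B$. By~\eqref{eq:BC}, $t^{1/(m-1)}u$ is nondecreasing, so $u(\cdot,t)\not\equiv0$ in $B$ for all $t>0$. Since $u(\cdot,t)$ is continuous in $B$ for $t\in I$, after a translation we have $u\ge c>0$ in $B_{2r}\times I$, for some ball $B_{2r}\subset B$. In the rest of the proof constants may depend on these choices, but not on the small parameter $\varepsilon$.

We write $x=(x_1,x')$ and fix $\kappa$ with $\kappa\sigma>N-1+\sigma/(m-1)$. Put
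$$
\delta=c_1\varepsilon^{\frac\sigma{m-1}},\qquad D=\varepsilon^{-\kappa},\qquad T=(D,D+1)\times\{|x'|<\varepsilon\},
$$
where $c_1$ is a small constant. For small $\varepsilon$ the datum $u_0+\delta\one_T$ belongs to $\mathcal F$. Let $\tilde u$ be the corresponding solution, and let $d=\tilde u-u$ and $g=\tilde u^m-u^m$. Then
$$
\partial_td+\LL g=0,\qquad0\le d^m\le g\le md .
$$

\noindent(i) \emph{The tube survives.} Let $U\le\min\{\delta,\tilde u\}$ be the solution with datum $\delta\one_T$. Take $\psi\in C_0^\infty(T)$ with $0\le\psi\le1$, $\int\psi\ge|T|/2$ and $|\LL\psi|\le C\varepsilon^{-\sigma}$. If $c_1$ is small, then for $t\in I$,
$$
\int U(\cdot,t)\psi\ge\delta|T|\big(\tfrac12-Ct\,\delta^{m-1}\varepsilon^{-\sigma}\big)\ge\tfrac14\delta|T| .
$$
On the other hand, testing the equation for $u$ with a cut-off of the exterior of $B_{D/2}$ gives $\int_Tu(\cdot,t)\le CD^{-\sigma}=o(\delta|T|)$. Hence $\langle d(\cdot,t)\rangle_T\ge\delta/8$, and by Jensen's inequality
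\begin{equation}\label{eq:tube}
\langle g(\cdot,t)\rangle_T\ge c\,\delta^m,\qquad t\in I .
\end{equation}

\noindent(ii) \emph{Its effect near the origin is small.} The function $\varphi=(1+x_1^2)^{-(1+\sigma)/2}$ satisfies $|\LL\varphi|\le C\varphi$. Testing with it and using Gronwall's lemma we get, for $t\in I$,
$$
\int_{B_{2r}}(d+g)(\cdot,t)\le C\eta,\qquad\eta:=\delta\,\varepsilon^{N-1}D^{-1-\sigma}.
$$
Both $d(\cdot,t)$ and $g(\cdot,t)$ are bounded in $W^{n,\infty}(B_{2r})$, since $\tilde u\ge u\ge c$ there. By interpolation, their $C^2(B_{2r})$ norms are at most $C\eta^\theta$, with $\theta=(n-2)/(n+N)$. We integrate the equation for $d$ over $I$ and separate short and long jumps. This gives
$$
\int_I\int_{|y|>r}g(x+y,t)\,d\nu(y)\,dt\le C\eta^\theta\qquad\text{for almost every }x\in B_r .
$$

We now keep only the jumps in the direction $e_1$, and average over $|x_1|<r/2$, $|x'|<\varepsilon$. By~\eqref{eq:tube} we obtain $\delta^mD^{-1-\sigma}\le C\eta^\theta$, that is,
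$$
\eta^{1-\theta}\le C\varepsilon^{N-1-\sigma}.
$$
Here $\eta$ is a constant times a power of $\varepsilon$, whose exponent depends only on $N$, $\sigma$ and $m$. Since $N-1-\sigma>0$ and $\theta\to1$ as $n\to\infty$, for $n$ large we reach a contradiction as $\varepsilon\to0$. \qed

\end{document}
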